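# Mass equidistribution for Ikeda lifts of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that, for every even $n\ge2$, the $L^2$-mass of Duke–Imamoğlu–Ikeda lifts equidistributes on $\mathrm{Sp}_{2n}(\mathbb Z)\backslash\mathbb H_n$ as the weight tends to infinity. So do their zero divisors. Mass equidistribution for these lifts was previously known only for $n=2$, and only under the Generalized Riemann Hypothesis.

## 1. Introduction

Let $\Gamma=\mathrm{Sp}_{2n}(\mathbb Z)$, and let $\mu$ be the invariant probability measure on $\Gamma\backslash\mathbb H_n$. A Siegel cusp form $F$ of weight $k$ defines a probability measure
$$d\mu_F=\frac{|F(Z)|^2(\det Y)^k}{\langle F,F\rangle}\,\frac{dX\,dY}{(\det Y)^{n+1}},\qquad Z=X+iY.$$
The mass equidistribution conjecture of Cogdell and Luo [CL] predicts that $\mu_F\to\mu$ along Hecke eigenforms with $k\to\infty$. For $n=1$ this is the theorem of Holowinsky and Soundararajan [HS]. For $n>1$, the best previous results known to me are these.

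* Liu [L] treated Ikeda lifts tested against degenerate Klingen Eisenstein series.
* Katsurada and Kim [KKi] treated Ikeda lifts of degree $n\ge4$ tested against the Siegel Eisenstein series, assuming the holomorphy of a certain Dirichlet series.
* Jääsaari, Lester and Saha [JLS] proved the conjecture for Saito–Kurokawa lifts, which are the Ikeda lifts of degree $2$, assuming GRH.

We prove the conjecture for all Ikeda lifts, with no hypothesis.

**Theorem 1.** *Fix an even $n\ge2$. Let $F$ run through any sequence of Ikeda lifts of degree $n$ with weights $k\to\infty$. Then*
$$\int\phi\,d\mu_F\longrightarrow\int\phi\,d\mu$$
*for every bounded continuous $\phi$ on $\Gamma\backslash\mathbb H_n$. The same holds for every continuous $\phi$ that is $O((\det Y)^a)$ on Siegel's fundamental domain, for some $a<n/2$.*

**Corollary 2.** *Along any such sequence, $k^{-1}[\operatorname{div}F]\to-\frac{i}{2\pi}\partial\bar\partial\log\det Y$ as currents on $\mathbb H_n$.*

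The proof gives no rate of convergence, and it does not apply to eigenforms that are not lifts.

**Method.** As in [JLS], the problem reduces to shifted sums $\sum_{T\asymp k}A(T)A(T+S)$ of normalized Fourier coefficients. In [JLS] the terms are bounded in absolute value, using GRH. We instead find cancellation.

The coefficient $A(T)$ essentially depends only on $\det T$. Each small prime dividing the upper left $(n-1)\times(n-1)$ minor of $T$ gives a rational unipotent substitution that preserves $\det T$ and the integrality of $T$. Two applications of Cauchy–Schwarz along these substitutions reduce any shift $S\neq0$ to a shift of rank one. The rank one sum splits into sums controlled by modularity in degree one, and bilinear forms in the Jacobi symbol.

It follows that every limit of $\mu_F$ is invariant under real translations, and hence under $\mathrm{Sp}_{2n}(\mathbb R)$. No asymptotic formula for $S=0$ is needed.

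The spreading argument of §5 is modelled on Hooley's work on roots of congruences [H]. Section 6 uses the $q$-analogue of van der Corput's method, due to Heath-Brown and Graham–Ringrose [GR].

## 2. Notation and quoted results

Implied constants may depend on $n$, $\varepsilon$ and fixed data, but never on $k$ or on the form. The symbol $o(1)$ refers to $k\to\infty$ unless stated otherwise. Put $e(x)=e^{2\pi ix}$ and
$$\kappa=k-\tfrac{n-1}2,\qquad s=\kappa-1,\qquad N=\tfrac{n(n+1)}2,\qquad H=k^{n-1}.$$

Let $\mathcal P$ be the cone of positive definite real $n\times n$ matrices, $\Lambda$ the lattice of half-integral symmetric matrices, and $\Lambda^+=\Lambda\cap\mathcal P$. Write $T[\gamma]={}^t\gamma T\gamma$ and $D_T=\det 2T$. A sum over $T/\!\sim$ runs over $\mathrm{GL}_n(\mathbb Z)$-classes. If $K\subset\mathcal P$ is compact, the class of $T$ has $O_K(1/|\mathrm{Aut}\,T|)$ members in $kK$.

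The letter $d$ denotes a fundamental discriminant (possibly $1$) of sign $(-1)^{n/2}$, and $\mathcal L(d)=L(n/2,\chi_d)$. We call $f$ the *conductor* of $|d|f^2$, and write $D_T=|d_T|f_T^2$ for $T\in\Lambda^+$. For an integral $m\times m$ matrix $B$, put
$$\Psi(B)=\prod_{i=1}^{m-1}\gcd(i\times i\text{ minors of }B).$$

Let $k$ be even and let $h=\sum c(m)e(mz)\in S^+_\kappa(\Gamma_0(4))$ be a Hecke eigenform, scaled to have real coefficients. Let $g$ be its Shimura correspondent, with normalized eigenvalues $\lambda(m)$ and Satake parameters $\alpha_p$, $|\alpha_p|=1$. The Ikeda lift $F$ of $h$ has Fourier coefficients [I]
$$a(T)=c(|d_T|)\,f_T^{\,s}\prod_p\widetilde F_p(T,\alpha_p).$$
Here $\widetilde F_p(T,\cdot)$ is a real symmetric Laurent polynomial. It depends only on the $\mathrm{GL}_n(\mathbb Z_p)$-class of $T$, and equals $1$ if $p\nmid f_T$. Put $c_0^2=(4\pi)^\kappa\langle h,h\rangle/\Gamma(\kappa)$ and
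$$b(m)=\frac{c(m)}{c_0m^{s/2}},\qquad A(T)=\frac{a(T)}{c_0D_T^{s/2}}=b(|d_T|)\prod_p\widetilde F_p(T,\alpha_p).$$
Set $b(x)=0$ unless $x$ is a positive integer.

We use the following known results.

**(Q1)** We have $b(m)^2\ll(km)^{1/2+\varepsilon}$ and $|b(|d|f^2)|\le\tau(f)^2|b(|d|)|$.

The second bound follows from the Hecke relations and Deligne's bound. The first then follows from the Kohnen–Zagier formula [KZ], which in analytic normalization reads $b(|d|)^2\asymp L(\frac12,g\otimes\chi_d)/L(1,\mathrm{sym}^2g)$, together with the convexity bound and [HL].

**(Q2)** (Ikeda–Katsurada [IK, §§4–6].) There is $C=C(n)\ge2$ such that, whenever $|\alpha|=1$,
$$|\widetilde F_p(T,\alpha)|\le(1+v_p(f_T))^C\,p^{v_p(\Psi(2T))/2}.$$
This is the local estimate behind their Theorem 3.2. Consequently $|A(T)|$, and $|b(D_T/f^2)|$ for every integer $f\geq1$, are at most
$$A^*(T):=|b(|d_T|)|\,\tau(f_T)^C\,\Psi(2T)^{1/2}.$$

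**(Q3)** (Katsurada–Kawamura [KKa], as stated in [KKi, Theorem 2.1].) With classically normalized $L$-functions and a constant $a_n\neq0$,
$$\frac{\langle F,F\rangle}{\langle h,h\rangle}=a_n2^{4k-2nk}\pi^{k-nk}\Gamma(k)L(k,g)\prod_{i=1}^{n/2-1}\Gamma(2k-2i)L(2k-2i,g\otimes g).$$
These $L$-values are absolutely convergent Euler products and are $\asymp1$. Let $\Gamma_n(x)=\pi^{n(n-1)/4}\prod_{j=0}^{n-1}\Gamma(x-j/2)$. The duplication formula gives
$$\langle F,F\rangle\asymp c_0^2(2\pi)^{-nk}\Gamma_n(k).$$

**(Q4)** (Siegel's mass formula [K, Theorems 6.8.1 and 5.6.3].) For positive definite $B\in\mathrm{Sym}_m(\mathbb Z)$ with $m\ge2$ and determinant $\Delta$, the sum of $1/|\mathrm{Aut}|$ over the genus of $B$ is $c_m\Delta^{(m+1)/2}\prod_p\delta_p(B)^{-1}$. Here $\delta_p(B)^{-1}$ is comparable, uniformly in $p$, to the volume of the $\mathrm{GL}_m(\mathbb Z_p)$-orbit of $B$ in $\mathrm{Sym}_m(\mathbb Z_p)$.

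Suppose $p$ is odd and $v=v_p(\Delta)\le1$. Then the sum of $\delta_p^{-1}$ over the local classes with determinant in $\Delta\mathbb Z_p^{\times2}$ is $p^{-v}(1+O(p^{-2}))$. The only exception is $m=2$, $v=0$, where it is $(1-(\frac{-\Delta}p)/p)^{-1}$.

**(Q5)** (Elliott; Granville–Soundararajan [GS, Proposition 2.2].) For all but $X^{1/10+o(1)}$ primitive characters $\chi$ of conductor at most $X$, as $X\to\infty$,
$$L(1,\chi)\ll\prod_{p\le(\log X)^{20}}|1-\chi(p)/p|^{-1}.$$

**(Q6)** Let $G=\mathrm{PGL}_n$. For $T\in\Lambda^+$ choose a real matrix $g_T$ with $T[g_T]=1$. Let $\mathbf H_T=\mathrm{SO}(T)$ if $n\ge4$. If $n=2$, let $\mathbf H_T$ be the torus of proper similitudes of $T$ modulo scalars. Let $m_T$ be the image in $G(\mathbb Q)\backslash G(\mathbb A)$ of the invariant probability measure on $\mathbf H_T(\mathbb Q)\backslash\mathbf H_T(\mathbb A)$ under $y\mapsto yg_T$.

*If $D_T\to\infty$ with $f_T$ bounded, then every weak limit of $m_T$ is a probability measure invariant under the image of $\mathrm{SL}_n(\mathbb A)$.*

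For $n=2$ this is the adelic form of Duke's theorem [ELMV, Theorem 4.6]. For $n\ge4$ it follows from [EMMV, Theorem 1.5 and §3]. Indeed, $m_T$ is an average of $G(\widehat{\mathbb Z})$-translates of the Spin-orbits attached there to the forms in the genus of $T$. The volumes of these orbits tend to infinity because the content of $T$ is bounded.

## 3. The coefficients of $h$

Put $\psi_m(y)=\Gamma(s)^{-1/2}(4\pi my)^{s/2}e^{-2\pi my}$. Under the probability measure $\psi_m^2\,dy/y$, the variable $4\pi my$ has the Gamma law with mean and variance $s$. The mass of $h$ is the probability measure on $\Gamma_0(4)\backslash\mathbb H$ given by
$$d\nu=\frac{y^\kappa|h|^2}{\langle h,h\rangle}\frac{dx\,dy}{y^2}=\frac{4\pi}s\Big|\sum_mb(m)\psi_m(y)e(mx)\Big|^2\frac{dx\,dy}y.\tag{3.1}$$

Let $\mathrm{ht}(z)=\max_{\gamma\in\mathrm{SL}_2(\mathbb Z)}\operatorname{Im}\gamma z$. The unimodular lattice $y^{-1/2}(\mathbb Zz+\mathbb Z)$ has minimum $\mathrm{ht}(z)^{-1/2}$. It has $O(1+R^2)$ primitive vectors of length at most $R$. Moreover, uniformly for $Q\ge3$ and $R\ge1$,
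$$\#\{\gamma\in\Gamma_\infty\backslash\Gamma_1(Q):\operatorname{Im}\gamma z\ge R^{-2}\}=\frac{R^2}{\mathrm{vol}(\Gamma_1(Q)\backslash\mathbb H)}+O\big(R\,\mathrm{ht}(z)^{1/2}\log2R\big),\tag{3.2}$$
where $\Gamma_\infty$ is the group of integer translations.

If $\mathrm{ht}(z)>R^2$, then (3.2) follows from the preceding bound. Otherwise, remove the primitivity condition by Möbius inversion, where only divisors up to $R\,\mathrm{ht}(z)^{1/2}$ occur. Then use that a residue class modulo $Q$ of the lattice has $\pi r^2/Q^2+O(1+r\,\mathrm{ht}(z)^{1/2})$ points of length at most $r$.

**Lemma 3.1.** *For $X\ge1$,*
$$\sum_{m\le X}b(m)^2\ll X+k^{5/6+\varepsilon}X^{1/2}.$$
*Moreover, $\int\mathrm{ht}^{1/2}\,d\nu\ll k^{1/3+\varepsilon}$.*

*Proof.* Put $R^2=8\pi X/s$ and $V(m)=\int_{R^{-2}}^\infty\psi_m^2\,dy/y$. By Chebyshev's inequality, $V(m)\ge\frac12$ for $m\le X$. The strip $0\le x\le1$, $y\ge R^{-2}$ covers $\Gamma_0(4)\backslash\mathbb H$ at most $O(1+R^2)$ times. So (3.1) gives
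$$\sum_mb(m)^2V(m)\ll X+k.$$
For $X\le k$, (Q1) also gives $\sum_{m\le X}b(m)^2\ll k^{1/2+\varepsilon}X^{3/2}$. The geometric mean of the two bounds, with exponents $\frac23$ and $\frac13$, proves the first claim.

Write $h(z)=h_0(4z)+h_1(4z)$, separating even and odd $m$. Since $h$ lies in the plus space, $(h_0,h_1)$ transforms under a unitary Weil representation (see [EZ, §5], [KZ]). Thus $y^\kappa(|h_0|^2+|h_1|^2)$ is $\mathrm{SL}_2(\mathbb Z)$-invariant. Using $\mathrm{ht}(z)\le4\,\mathrm{ht}(4z)$ and Parseval's identity, we obtain
$$\int\mathrm{ht}^{1/2}d\nu\ll1+\int_{\substack{0\le x\le1\\ y\ge1/4}}y^{1/2}d\nu\ll1+\frac1k\sum_mb(m)^2\min\Big\{\Big(\frac km\Big)^{1/2},\Big(\frac km\Big)^2\Big\}.$$
Apply the first claim on dyadic ranges. ∎

**Lemma 3.2.** *Let $X\ge k^{9/5}$ and let $P$ be a set of odd primes $p\le(\log X)^{20}$. For $p\in P$, let $\theta_p:\mathbb Z/p\to[-2,2]$ have mean zero. Then, uniformly in these data,*
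$$\sum_{m\le X}b(m)^2\prod_{p\in P}\Big(1+\frac{\theta_p(m)}p\Big)\ll X.$$
*Moreover, $\sum_{|d|\le X}b(|d|)^2\mathcal L(d)^2\ll X$.*

*Proof.* Keep $R$ and $V$ as above. Let $q$ be odd and squarefree, and let $(j,q)=1$. The function
$$\Phi(z)=y^\kappa h(z+j/q)\overline{h(z)}/\langle h,h\rangle$$
is invariant under $\Gamma'=\Gamma_1(4q^2)$.

The matrix $\left(\begin{smallmatrix}q&j\\0&q\end{smallmatrix}\right)$ lies in the double coset defining Shimura's operator $T(q^2)$ [S]. This double coset has $\prod_{p\mid q}p(p+1)$ cosets, and the sum of the corresponding unitary slash operators acts on $h$ by $q\lambda(q)$. Each coset contributes equally to the inner product with $h$. So the mean of $\Phi$ over $\Gamma'\backslash\mathbb H$ is $O(\tau(q)/q)$.

The index of $\Gamma'$ is $O(q^4)$, and $\mathrm{ht}(z)\le q^2\mathrm{ht}(z+j/q)$. Cauchy–Schwarz and Lemma 3.1 therefore give $\int_{\Gamma'\backslash\mathbb H}|\Phi|\,\mathrm{ht}^{1/2}\ll q^5k^{1/3+\varepsilon}$. Integrate $\Phi$ over the strip $0\le x\le 1$, $y\ge R^{-2}$, and apply (3.2). This gives
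$$\sum_mb(m)^2V(m)e(jm/q)\ll X\frac{\tau(q)}q+q^5k^{5/6+\varepsilon}X^{1/2}\log X\ll X\frac{\tau(q)}q+q^5X^{29/30}.\tag{3.3}$$

The product in the lemma is nonnegative, so we may replace the cutoff $m\le X$ by $2V(m)$. Expand the product as $\sum_q\theta_q(m)/q$, where $\theta_q=\prod_{p\mid q}\theta_p$. Each $\theta_q$ is a linear combination of the $e(jm/q)$ with $(j,q)=1$, and the coefficients have $\ell^1$-norm at most $\tau(q)\sqrt q$. By (3.3), the terms with $q\le X^{1/200}$ contribute $O(X)$. By Rankin's trick, the others contribute
$$\ll X\cdot X^{-1/8000}\prod_{p\le(\log X)^{20}}(1+2p^{-39/40})\ll X.$$

For $n\ge4$ the last claim follows from $\mathcal L(d)\ll1$. For $n=2$, apply (Q5) and the first claim with $\theta_p(m)=2(\frac{-m}p)$. By (Q1), the exceptional $d$ contribute $\ll X^{1/10+\varepsilon}(kX)^{1/2}\ll X$. ∎

**Lemma 3.3.** *Fix $C\ge1$ and an integer $f\ge1$, and put $v(D)=b(D/f^2)$. Let $u$ be any complex sequence supported in $[k^n/C,Ck^n]$. Let $q\ne0$ and $J\ge1$ be integers with $|q|J\le CH$. Then*
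$$\sum_{1\le j\le J}\Big|\sum_Du(D)v(D+qj)\Big|\ll\|u\|_2\,k^{n/2}J\,(J^{-1/4}+k^{-1/16}).$$

*Proof.* Split $j$ into classes modulo $f^2$ and apply Cauchy–Schwarz. It then suffices to show, for $|\theta_j|\le1$, that
$$\sum_{m\asymp k^n}\Big|\sum_{0\le j\le J}\theta_jb(m+qj)\Big|^2\ll k^nJ^2(J^{-1/2}+k^{-1/8}).\tag{3.4}$$

Choose $I=[c_1/H,c_2/H]$ so that $\int_I\psi_m^2\,dy/y\ge\frac12$ for all these $m$. In $L^2(dy/y)$ we have $\langle\psi_m,\psi_{m'}\rangle=(2\sqrt{mm'}/(m+m'))^s$, so $\|\psi_m-\psi_{m+qj}\|^2\ll1/k$. Hence the left side of (3.4) is
$$\ll k^{n-1}J^2+\sum_{m\in\mathbb Z}\int_I\Big|\sum_j\theta_jb(m+qj)\psi_{m+qj}(y)\Big|^2\frac{dy}y.$$
Let $\sigma$ be the image of $\nu|_{[0,1]\times I}$ under $z\mapsto qx\bmod1$. By Parseval's identity and the large sieve, the last term is
$$\ll k\int\Big|\sum_j\theta_je(-j\alpha)\Big|^2d\sigma(\alpha)\ll kJ^2\sup_{\mathfrak a}\sigma(\mathfrak a),$$
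where $\mathfrak a$ runs over arcs of length $1/J$.

We have $\sigma(\mathfrak a)\le\int\mathcal N\,d\nu$, where $\mathcal N(z)$ counts the $\gamma=\left(\begin{smallmatrix}a&*\\c&d'\end{smallmatrix}\right)\in\Gamma_\infty\backslash\mathrm{SL}_2(\mathbb Z)$ with $\operatorname{Im}\gamma z\in I$ and $q\operatorname{Re}\gamma z\in\mathfrak a$. To bound $\mathcal N(z)$ we may assume $y=\mathrm{ht}(z)$. Then
$$|cz+d'|\asymp(yH)^{1/2},\qquad 0<|c|\ll C_1:=(H/y)^{1/2}.$$
Since $\gamma z=a/c-1/(c(cz+d'))$, the fraction $qa/c$ lies in an arc of length $O(C_1/(|c|J))$. This leaves $O\big((q,c)+\min(|c|,C_1/J)\big)$ residues $a\bmod c$. Each determines $d'\bmod c$, and so allows $O((yH)^{1/2}/|c|)$ values of $d'$. Summing over $c$ gives
$$\mathcal N(z)\ll k^\varepsilon(H\,\mathrm{ht}(z))^{1/2}+HJ^{-1}\log2J.$$
Since $H\ge k$, Lemma 3.1 gives $\sigma(\mathfrak a)\ll H(k^{-1/8}+J^{-1/2})$. This proves (3.4). ∎

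## 4. Mean squares

**Lemma 4.1.** *Fix $m\ge1$, and let $\mathrm{sq}(\Delta)$ denote the squarefull part of $\Delta$. Summing over classes of positive definite $B\in\mathrm{Sym}_m(\mathbb Z)$, we have*
$$\sum_{\det B=\Delta}\frac{\Psi(B)}{|\mathrm{Aut}\,B|}\ll\Delta^{(m-1)/2}\,\mathrm{sq}(\Delta)^\varepsilon.$$
*If $m=2$, the right side must be multiplied by $L(1,\chi)$, where $\chi$ is the character of $\mathbb Q(\sqrt{-\Delta})$.*

*Proof.* The case $m=1$ is trivial. We claim that the matrices in $\mathrm{Sym}_m(\mathbb Z_p)$ with elementary divisors $p^{a_1}\mid\dots\mid p^{a_m}$ have volume $O_m(p^{-\sum(m+1-i)a_i})$.

By scaling we may assume $a_1=0$. If the rank modulo $p$ is $j$, then some principal $j\times j$ minor is a unit. Given the entries in those rows and columns, the Schur complement is uniformly distributed in $\mathrm{Sym}_{m-j}(\mathbb Z_p)$. The claim follows by induction.

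On this set, the $p$-part of $\Psi$ is $p^{\sum(m-i)a_i}$. So its integral over $\{v_p(\det B)=v\}$ is $O((v+1)^mp^{-v})$. Use this in (Q4) when $p=2$ or $p^2\mid\Delta$, and use the explicit values in (Q4) at all other primes. ∎

**Lemma 4.2.** *Uniformly for $X,f_0\ge1$,*
$$\sum_{\substack{T/\sim\\D_T\le X,\ f_T\ge f_0}}\frac{A^*(T)^2}{|\mathrm{Aut}\,T|}\ll X^{(n+1)/2}f_0^{-1/2}+k^{9/10+\varepsilon}X^{n/2+\varepsilon}.$$
*In particular, for compact $K\subset\mathcal P$,*
$$\sum_{T\in\Lambda\cap kK,\ f_T\ge f_0}A^*(T)^2\ll_Kk^N(f_0^{-1/2}+k^{-1/20}).\tag{4.1}$$

*Proof.* For all $X'\ge1$ we have
$$\sum_{|d|\le X'}b(|d|)^2\mathcal L(d)\ll X'+k^{9/10+\varepsilon}X'^{1/2}.$$
For $X'\ge k^{9/5}$ this follows from Lemma 3.2. For smaller $X'$ it follows from Lemma 3.1 and $\mathcal L(d)\ll\log k$. By Lemma 4.1, the sum to be estimated is
$$\ll X^{(n-1)/2}\sum_{f_0\le f\le\sqrt X}f^\varepsilon\sum_{|d|\le X/f^2}b(|d|)^2\mathcal L(d).$$
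Insert the previous bound and sum over $f$. ∎

## 5. Symmetries that preserve the determinant

For $T\in\mathcal P$ write
$$2T=\begin{pmatrix}B&r\\{}^tr&2t\end{pmatrix},\qquad\Delta_T=\det B,\qquad\rho_T=B^{-1}r,$$
so that $D_T=2t\Delta_T-\mathrm{adj}(B)[r]$. The triple $(B,\rho_T,D_T)$ determines $T$. For any symmetric $T$ and $x\in\mathbb R^{n-1}$ put
$$T^x=T\left[\begin{pmatrix}1_{n-1}&x\\0&1\end{pmatrix}\right].$$
This substitution fixes $B$ and $D_T$, and replaces $\rho_T$ by $\rho_T+x$.

Fix integers $M,z\ge1$ and let $\mathbb T=(\mathbb R/\mathbb Z)^{n-1}$. For $T\in\Lambda^+$ put
$$P(T)=\{p\le z:\ p\nmid2MD_T,\ p\,\|\,\Delta_T\}.$$
For $p\in P(T)$, define $\omega_p\in(p^{-1}\mathbb Z/\mathbb Z)^{n-1}$ by $M\omega_p\equiv\rho_T\pmod{\mathbb Z_p^{n-1}}$. The last column of $\mathrm{adj}(2T)$ is $\Delta_T(-\rho_T,1)$. It is nonzero modulo $p$, so $\omega_p\ne0$. Put
$$\Omega(T)=\Big\{-2\sum_{p\in I}\omega_p:I\subset P(T)\Big\}\subset\mathbb T,\qquad\mathcal X(T)=\{x\in\mathbb Q^{n-1}:x/M\bmod1\in\Omega(T)\}.$$
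The set $\Omega(T)$ has $2^{|P(T)|}$ elements. It depends only on $T$ modulo $\prod_{p\le z}p^2$, and is unchanged when that residue is multiplied by a unit. Let $\lambda_T$ be the uniform probability measure on $\Omega(T)$. Then
$$|\widehat\lambda_T(\xi)|^2=\prod_{p\in P(T)}\cos^2(2\pi\,\xi\cdot\omega_p)\qquad(\xi\in\mathbb Z^{n-1}).\tag{5.1}$$

Let $x\in\mathcal X(T)$ correspond to the subset $I$. Then
$$T^x\in\Lambda^+\quad\text{and}\quad T^x\equiv T\pmod{M\Lambda}.$$
Indeed, $x\in M\mathbb Z_p^{n-1}$ for every prime $p\notin I$. For $p\in I$ we have $\rho_T+x\equiv-\rho_T\pmod{\mathbb Z_p^{n-1}}$, and the triple $(B,-\rho_T,D_T)$ corresponds to $T[\mathrm{diag}(1,\dots,1,-1)]\in\Lambda$.

Passing from $T$ to $T^x$ changes the sign of $\omega_p$ exactly for $p\in I$. Hence $\mathcal X(T^x)=\mathcal X(T)-x$, and the sets $\{T^x:x\in\mathcal X(T)\}$ partition $\Lambda^+$. We call them *orbits*. On an orbit, the quantities $B$, $D_T$, $T\bmod M$, $|\Omega(T)|$ and $|\widehat\lambda_T|$ are constant.

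Call $T$ *reduced* if $\rho_T\in[0,M)^{n-1}$. Each orbit has exactly $|\Omega(T)|$ reduced members. If an orbit meets $kK$, with $K$ compact, then its reduced members lie in $kK'$ for a compact $K'$ depending only on $K$ and $M$.

We will show that $\lambda_T$ is usually close to Haar measure when $z$ is large.

**Lemma 5.1.** *Fix a compact $K\subset\mathcal P$ and integers $f_0,q\geq1$. Fix $\varphi:\Lambda/q\Lambda\to[0,1]$ invariant under multiplication by units. Let $\varphi^\natural(D)$ be the maximum of*
$$\mathbb E_{\gamma\in\mathrm{SL}_n(\mathbb Z/q)}\ \varphi(T[\gamma_0\gamma])$$
*over $T\in\Lambda^+$ with $D_T=D$ and $\gamma_0\in\mathrm{GL}_n(\mathbb Z/q)$. Then, uniformly for $D=|d|f^2$ with $f\le f_0$,*
$$\sum_{T\in\Lambda\cap kK,\ D_T=D}\varphi(T)\ll_{K,f_0}D^{(n-1)/2}\mathcal L(d)\,(\varphi^\natural(D)+o(1)).$$
*The implied constant is independent of $q$ and $\varphi$.*

*Proof.* Partition the forms with $D_T=D$ into packets: genera if $n\ge4$, and sets of forms of equal content if $n=2$. Choose a nonnegative $W\in C_c^\infty(\mathcal P/\mathbb R_{>0})$ with $W\ge1$ on $K$. For $T$ in a packet $\mathcal G$, define a function on $G(\mathbb Q)\backslash G(\mathbb A)=G(\mathbb Z)\backslash(G(\mathbb R)\times G(\widehat{\mathbb Z}))$ by
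$$\Theta(y_\infty,y_f)=\sum_{\gamma\in G(\mathbb Z)}W\big(1_n[(\gamma y_\infty)^{-1}]\big)\,\varphi\big(T[(\gamma y_f)^{-1}]\big).$$
It is continuous and compactly supported. It depends only on $T\bmod q$, so only finitely many such functions occur.

The adelic parametrization of the classes in $\mathcal G$ gives
$$\sum_{T'\in\mathcal G}W(T')\varphi(T')=2\,\mathrm{mass}(\mathcal G)\int\Theta\,dm_T,$$
where $\mathrm{mass}(\mathcal G)$ is the sum of $1/|\mathrm{Aut}|$ over those classes. Every average of $\Theta$ over a right $\mathrm{SL}_n(\widehat{\mathbb Z})$-orbit is $O_W(\varphi^\natural(D))$. By (Q6), $\int\Theta\,dm_T\ll_W\varphi^\natural(D)+o(1)$. Sum over the packets using Lemma 4.1. ∎

**Lemma 5.2.** *Fix a compact $K\subset\mathcal P$, integers $M,f_1\ge1$, and $0\ne\xi\in\mathbb Z^{n-1}$. Then*
$$\lim_{z\to\infty}\ \limsup_{k\to\infty}\ k^{-N}\sum_{T\in\Lambda\cap kK}b(D_T/f_1^2)^2\,|\widehat\lambda_T(\xi)|^2=0.$$

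*Proof.* By (4.1) we may restrict to $f_T\le f_0$, with $f_0$ fixed. We apply Lemma 5.1 to the function $\varphi$ given by (5.1).

Let $P$ be the set of primes $f_0<p\le z$ with $p\nmid2M$ and $\xi\not\equiv0\pmod p$. Let $p\in P$ satisfy $\chi_d(p)=1$. Let $T'=T[\gamma_0\gamma]$, with $\gamma$ uniformly random in $\mathrm{SL}_n(\mathbb Z/p^2)$. Write the last column of $E=\mathrm{adj}(2T')$ as $(w,\Delta)$.

Modulo $p$, the number $\Delta$ is the value of a nondegenerate split quadratic form at a uniformly random nonzero vector. Hence $p\mid\Delta$ with probability
$$\frac{p^{n/2-1}+1}{p^{n/2}+1}\ge\frac1p.$$
Condition on this event, which forces $w\not\equiv0\pmod p$. The law of $E$ is invariant under $E\mapsto E^{py}$ for integral $y$. This fixes $w\bmod p$ and adds $2p\,y\cdot w$ to $\Delta\bmod p^2$. So $\Delta/p\bmod p$ is uniform and independent of $w\bmod p$. Invariance under $\mathrm{SL}_{n-1}$ shows that the line spanned by $w\bmod p$ is uniform.

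Therefore $p\,\|\,\Delta$ with probability at least $1/(2p)$. Given this, $p\rho_{T'}=-w/(\Delta/p)$ is uniform in $\mathbb F_p^{n-1}\setminus\{0\}$, so the conditional mean of $\cos^2(2\pi\xi\cdot\omega_p)$ is at most $\frac12$. By the Chinese remainder theorem,
$$\varphi^\natural(|d|f^2)\le\Pi(d):=\prod_{p\in P}\Big(1-\frac{\mathbf 1_{\chi_d(p)=1}}{4p}\Big)\le1.$$

Each factor is a function of $|d|\bmod p$. It has the form $(1-\frac{p-1}{8p^2})(1+\theta_p(|d|)/p)$, with $\theta_p$ of mean zero and $|\theta_p|\le1$. By Lemma 5.1, Cauchy–Schwarz and both parts of Lemma 3.2, the upper limit in $k$ is
$$\ll\limsup_{k\to\infty}\ k^{-n}\sum_{|d|\ll k^n}b(|d|)^2\mathcal L(d)\Pi(d)\ll\prod_{p\in P}\Big(1-\frac{p-1}{8p^2}\Big)^{1/2}.$$
The constants are independent of $z$, and the product tends to $0$ as $z\to\infty$. ∎

## 6. A bilinear estimate for the Jacobi symbol

**Lemma 6.1.** *Fix an integer $q\ne0$. As $Q\to\infty$, uniformly in $u,v\in\ell^2(\mathbb Z)$,*
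$$\sum_{\substack{a\le Q\\a\text{ odd, squarefree}}}\Big|\sum_Du(D)\,v(D+qa)\Big(\frac Da\Big)\Big|=o(Q)\,\|u\|_2\|v\|_2.$$

*Proof.* Fix $0<\eta<1/3$. Discard the $a$ having a prime factor greater than $Q^{1-\eta}$, and those having no prime factor in $[1/\eta,Q^{\eta/2}]$. For large $Q$ there are $O(\eta Q)$ of these, and each contributes at most $\|u\|_2\|v\|_2$.

Any divisor of a remaining $a$ is a product of two integers not exceeding $Q^{1-\eta}$. To see this, multiply its prime factors in decreasing order, stopping once the product reaches $Q^\eta$.

It remains to bound the norm of the matrix with entries $\mathcal K(D,D+qa)=\theta_a(\frac Da)$, where $a$ runs over the remaining integers and $|\theta_a|\le1$. This is a band matrix of width $|q|Q$. So $\|\mathcal K\|\ll\sup_I\|\mathcal K_I\|$, where $\mathcal K_I$ retains only the rows in an interval $I$ of length $|q|Q$. Now
$$\|\mathcal K_I\|^4\le\operatorname{tr}(\mathcal K_I\mathcal K_I^*)^2\le\sum_{a_1-a_2=a_3-a_4}\Big|\sum_{D\in I\cap(I-l)}\Big(\frac D{a_1}\Big)\Big(\frac{D+l}{a_2}\Big)\Big(\frac D{a_3}\Big)\Big(\frac{D+l}{a_4}\Big)\Big|,$$
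where $l=q(a_1-a_2)$.

For each $a_1$, choose a prime factor $p\in[1/\eta,Q^{\eta/2}]$. There are $O(\eta Q^3)$ quadruples with $p\mid a_2a_3a_4$, and they contribute $O(\eta Q^4)$.

For any other quadruple, the summand has the form $(\frac Dp)\prod_{i=1}^8G_i(D)$. Here $|G_i|\le1$, and $G_i$ has a period $q_i\le Q^{1-\eta}$ prime to $p$. Replace $D$ by $D+\sum_it_iq_i$ and average over $t\in\{1,\dots,p\}^8$. This changes the sum by $O(Q^{1-\eta/2})$.

For fixed $D$, the $i$-th factor does not depend on $t_i$. Eight applications of Cauchy–Schwarz therefore remove all the $G_i$. They bound the $256$-th power of the absolute value of the average by
$$\mathbb E_{x\in\mathbb F_p,\ y\in\mathbb F_p^8}\prod_{\epsilon\in\{0,1\}^8}\Big(\frac{x+\epsilon\cdot y}p\Big).$$
The numbers $\epsilon\cdot y$ are distinct for all but a proportion $O(1/p)$ of the $y$. So this expression is $O(p^{-1/2})$ by Weil's bound.

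Thus $\|\mathcal K\|^4\ll Q^4(\eta^{1/512}+Q^{-\eta/2})$, with a constant independent of $\eta$. Let $Q\to\infty$ and then $\eta\to0$. ∎

## 7. Cancellation in shifted sums

A *weight* is a function $w(T)=W(T/k)\varphi(T)$ on $\mathrm{Sym}_n(\mathbb Q)$ of the following kind. Both factors are real and independent of $k$, and $W\in C_c^\infty(\mathcal P)$. For some integer $q\ge1$, the function $\varphi$ is supported on $q^{-1}\Lambda$ and periodic modulo $q\Lambda$.

Call $S\in\mathrm{Sym}_n(\mathbb Q)$ *null* if
$$\Sigma:=\sum_Tw(T)\,b(D_T/f_1^2)\,b(D_{T+S}/f_2^2)=o(k^N)\tag{7.1}$$
for every weight $w$ and all positive rationals $f_1,f_2$.

**Theorem 7.1.** *Every nonzero $S\in\mathrm{Sym}_n(\mathbb Q)$ is null.*

Since $n$ is even, scaling $T$ by a positive integer multiplies $D_T$ by a square. Nullity is therefore invariant under such scaling. In estimating a given sum (7.1), we may assume that $S\in\Lambda$, that $f_1,f_2$ are integers, and that $\varphi$ is the indicator of a class in $\Lambda/M\Lambda$.

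Write $u(D)=b(D/f_1^2)$, $v(D)=b(D/f_2^2)$ and $K=\operatorname{supp}W$. By (4.1), for every compact $K'\subset\mathcal P$,
$$\sum_{T\in\Lambda\cap kK'}\big(u(D_T)^2+v(D_{T+S})^2\big)\ll k^N.\tag{7.2}$$

### 7.1. Shifts of rank one

**Proposition 7.2.** *If $2S=\mathrm{diag}(0,\dots,0,\ell)$ with $\ell\ne0$, then $S$ is null.*

*Proof.* Here $D_{T+S}=D_T+\ell\Delta_T$. By (4.1), restricting $u$ to integers of conductor at most $f_0$ changes $\Sigma$ by $O(k^N(f_0^{-1/4}+o(1)))$. So we fix $f_0$ and make this restriction.

*Step 1: removing the dependence of $W$ on $\rho_T$.* For $\theta\in\mathbb T$ put
$$W^\circ(T,\theta)=\sum_{y\in\mathbb Z^{n-1}}W\big(T^{M(\theta+y)}/k\big).$$
All factors in $\Sigma$ other than $W$ are constant on orbits. Hence
$$\Sigma=\sum_{T\text{ reduced}}\varphi(T)\,u(D_T)\,v(D_T+\ell\Delta_T)\int_{\mathbb T}W^\circ(T,\theta)\,d\lambda_T(\theta).$$
Only $T\in kK'$ contribute, for a fixed compact $K'$. By Fourier expansion, the integral equals
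$$W_0(B/k,D_T/k^n)+O\Big(\sum_{\xi\ne0}|\xi|^{-n}|\widehat\lambda_T(\xi)|\Big).$$
Here $W_0$ is the mean of $W^\circ$ over $\mathbb T$. It is smooth, compactly supported and independent of $z$.

Apply Cauchy–Schwarz, (7.2) and Lemma 5.2, and let $z\to\infty$ after $k\to\infty$. This shows that replacing the integral by $W_0$ changes $\Sigma$ by $o(k^N)$.

Separate the variables of $W_0$ by Fourier inversion in its second argument, and absorb the resulting exponential into $u$. It now suffices to prove
$$\sum_B\Big|\sum_Du(D)\,v(D+\ell\Delta)\,R_B(D)\Big|=o(k^N),\qquad\Delta=\det B.\tag{7.3}$$
Here $B$ is even and integral, and $B/k$ lies in a fixed compact set of positive definite matrices, so $\Delta\asymp H$. The number $R_B(D)$ counts reduced $T$ with block $B$, with $D_T=D$ and with $\varphi(T)=1$. We prove (7.3) uniformly for all complex $u$ with $\|u\|_2^2\ll k^n$, supported on integers $D\asymp k^n$ of conductor at most $f_0$.

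*Step 2: the local factors of $R_B$.* Let $r_0,t_0$ be the residues of $r,t$ prescribed by $\varphi$. If $B$ is not in its prescribed class, then $R_B=0$. Otherwise $R_B=\prod_pR_p$, where
$$R_p(D)=\#\Big\{r\in\mathbb Z_p^{n-1}/MB\mathbb Z_p^{n-1}:\ r\equiv r_0\ (M),\ \ \frac{D+\mathrm{adj}(B)[r]}{2\Delta}\in t_0+M\mathbb Z_p\Big\}.$$
Write $\Delta=\Delta_1\Delta_2$, where $\Delta_2$ is the product of the primes $p\,\|\,\Delta$ with $p\nmid2M$. If $p\nmid2M\Delta$, then $R_p=1$. If $p\mid\Delta_2$, then $\mathrm{adj}(B)$ has rank one modulo $p$, so $R_p(D)=1\pm(\frac Dp)$ with a sign depending only on $B$. Thus
$$R_B(D)=R_B'(D)\sum_{a\mid\Delta_2}\pm\Big(\frac Da\Big),\qquad R'_B=\prod_{p\mid2M\Delta_1}R_p.$$
We need two facts about $R'_B$ on the support of $u$.

(i) If $y\in\mathbb Z_p^\times$ and $y\equiv1\pmod M$, the substitution $r\mapsto yr$ gives $R_p(y^2D)=R_p(D)$. So the support of $u$ splits into $O(\Delta_1^\varepsilon)$ sets $\mathcal C$ on which $R'_B$ is constant. This partition depends on $B$ only through $\Delta_1$.

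(ii) We have $R'_B(D)\ll\Delta_1^\varepsilon\Psi(B)$. To prove this, put $m=v_p(\Delta)$ and $j=v_p(D)$. The group $\mathbb Z_p^{n-1}/B\mathbb Z_p^{n-1}$ has order $p^m$. If $j<m$, the solutions of $\mathrm{adj}(B)[r]\equiv-D\pmod{p^m}$ form a proportion at most $8p^{j-m}$ of each $\mathbb Z_p^\times$-orbit. So in all cases
$$R_p(D)\le8p^{\,j+(n-1)v_p(M)}.$$
This is $O(1)$ for the finitely many primes with $p\mid2M$ or $p\le f_0$.

Any other prime $p\mid\Delta_1$ has $m\ge2$ and $j\le1$. Suppose that $j=1$ and $p\nmid\Psi(B)$. Then $B$ has corank one modulo $p$. So, modulo $p^2$, $\mathrm{adj}(B)[r]$ is a unit times the square of a linear form, and $R_p(D)=0$. Thus $R_p(D)\le8\gcd(p,\Psi(B))$ for these primes, which proves (ii).

By (i), (ii) and Lemma 4.1 in dimension $n-1$, the left side of (7.3) is $O(H^{(n-2)/2}\mathcal S)$, where
$$\mathcal S=\sum_{\Delta_1}\Delta_1^\varepsilon\sum_{\mathcal C}\ \sum_{\substack{aj\ll H/\Delta_1\\a\text{ odd, squarefree}}}\Big|\sum_{D\in\mathcal C}u(D)\Big(\frac Da\Big)v(D+\ell\Delta_1aj)\Big|.$$
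Since $H^{n/2}k^n=k^N$, we must show that $\mathcal S=o(Hk^n)$.

*Step 3: the bilinear estimates.* Fix $\Delta_1$, $\mathcal C$ and a dyadic range $J/2<j\le J$. For each $a\ll H/(\Delta_1J)$, apply Lemma 3.3 with $q=\ell\Delta_1a$. The sum over $a$ and $j$ is then
$$\ll Hk^n\Delta_1^{-1}(J^{-1/4}+k^{-1/16}).$$
Each $\Delta_1$ is a squarefull number times a divisor of $2M$, so $\sum\Delta_1^{-2/3}$ converges. Hence, for any $J_0\ge1$, the terms with $j>J_0$ or $\Delta_1>J_0$ contribute
$$\ll Hk^n(J_0^{-1/4}+k^{-1/16}\log k).$$
For fixed $J_0$, boundedly many triples $(\Delta_1,\mathcal C,j)$ remain. Each contributes $o(Hk^n)$, by Lemma 6.1 with $q=\ell\Delta_1j$ and with $v$ truncated to $D\ll k^n$. Letting $J_0\to\infty$ completes the proof. ∎

### 7.2. Differencing the shift

**Proposition 7.3.** *Suppose that $S^x-S$ is null for all $x\in\mathbb Q^{n-1}$ outside a proper linear subspace $\mathcal V\subset\mathbb R^{n-1}$. Then $S$ is null.*

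*Proof.* The hypothesis is invariant under scaling, so we may use the normalization above. Fix $\eta>0$. The implied constants below are independent of $\eta$ and $z$.

Call $T$ *good* if $|\widehat\lambda_T(\xi)|\le\eta$ for all $0<|\xi|\le1/\eta$. This is a congruence condition, and it is constant on orbits. By Lemma 5.2, (7.2) and Cauchy–Schwarz, we can fix $z$ so large that the other $T$ contribute $O(\eta k^N)$ to $\Sigma$ for large $k$.

Let $\Sigma'$ be the sum over good $T$. Let $\mathcal O$ run over the good orbits meeting $kK$, and let $n_{\mathcal O}$ be the number of reduced members of $\mathcal O$. By Cauchy–Schwarz,
$$|\Sigma'|^2\le\Big(\sum_{\mathcal O}n_{\mathcal O}\,u(D_{\mathcal O})^2\Big)\Big(\sum_{\mathcal O}\frac1{n_{\mathcal O}}\Big|\sum_{T\in\mathcal O}w(T)v(D_{T+S})\Big|^2\Big).$$
The first factor is $O(k^N)$ by (7.2). The second factor equals
$$\sum_x\ \sum_{\substack{T\text{ good}\\ \mathcal X(T)\ni x}}\frac{w(T)w(T^x)}{|\Omega(T)|}\,v(D_{T+S})\,v(D_{T^x+S}).\tag{7.4}$$
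Only $x$ with $|x|\le C_K$ and with denominator dividing $\prod_{p\le z}p$ occur. These form a finite set independent of $k$.

Suppose $x\notin\mathcal V$. The coefficient in the inner sum, including the summation conditions, is a weight. Also
$$D_{T^x+S}=D_{T+S^{-x}}.$$
Take $T+S$ as the new variable. This changes the smooth factor by $O(1/k)$, at a total cost of $O(k^{N-1})$. We obtain a sum of the form (7.1) with shift $S^{-x}-S$. By hypothesis it is $o(k^N)$.

Now consider $x\in\mathcal V$. Let $\mathcal V'\subset\mathbb T$ be the image of $\{x/M:x\in\mathcal V,\ |x|\le C_K\}$. It is compact and has Haar measure zero. Probability measures whose nonzero Fourier coefficients tend to zero converge weakly to Haar measure. So $\lambda_T(\mathcal V')\le\delta(\eta)$ for all good $T$, where $\delta(\eta)\to0$ as $\eta\to0$, independently of $z$.

Use $2|v_1v_2|\le v_1^2+v_2^2$ and the symmetry $(T,x)\mapsto(T^x,-x)$. The terms of (7.4) with $x\in\mathcal V$ then contribute
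$$\ll\sum_{T\in\Lambda\cap kK,\ T\text{ good}}v(D_{T+S})^2\,\lambda_T(\mathcal V')\ll\delta(\eta)k^N.$$
Therefore $\limsup k^{-N}|\Sigma|\ll\eta+\delta(\eta)^{1/2}$. Let $\eta\to0$. ∎

*Proof of Theorem 7.1.* Write $S=\left(\begin{smallmatrix}S_0&\sigma\\{}^t\sigma&*\end{smallmatrix}\right)$. Then
$$S^x-S=\begin{pmatrix}0&S_0x\\{}^t(S_0x)&2\sigma\cdot x+S_0[x]\end{pmatrix}.$$

1. If $S_0=0$ and $\sigma=0$, apply Proposition 7.2.
2. If $S_0=0$ and $\sigma\ne0$, then $S^x-S$ is a nonzero matrix of type 1 whenever $\sigma\cdot x\ne0$. Apply Proposition 7.3.
3. If $S_0\ne0$, then $S^x-S$ is of type 2 whenever $S_0x\ne0$. Apply Proposition 7.3 again. ∎

**Corollary 7.4.** *For $0\ne S\in\Lambda$ and $W\in C_c^\infty(\mathcal P)$,*
$$\sum_{T\in\Lambda}W(T/k)A(T)A(T+S)=o(k^N).$$

*Proof.* Fix $f_0$, and let $f'_T$ be the part of $f_T$ composed of primes $p\le f_0$. Put
$$A_0(T)=\mathbf 1_{f'_T\le f_0}\ b(D_T/f_T'^2)\prod_{p\le f_0}\widetilde F_p(T,\alpha_p).$$
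Then $|A_0|\le A^*$, and $A_0(T)=A(T)$ when $f_T\le f_0$. By (4.1), replacing $A$ by $A_0$ costs $O(k^N(f_0^{-1/4}+o(1)))$.

The matrices in $\Lambda\otimes\mathbb Z_p$ with a given value of $v_p(f_T)$ form a finite union of compact open $\mathrm{GL}_n(\mathbb Z_p)$-orbits. Hence
$$A_0(T)=\sum_{f\le f_0}\varphi_f(T)\,b(D_T/f^2),$$
where the $\varphi_f$ are periodic, with period and size bounded in terms of $f_0$ alone. Split into residue classes, apply Theorem 7.1, and let $f_0\to\infty$. ∎

## 8. Proofs of the main results

From now on $Z=X+iY\in\mathbb H_n$. Put $d^*Y=(\det Y)^{-(n+1)/2}dY$ and
$$\psi_T(Y)=\Gamma_n(s)^{-1/2}\det(4\pi TY)^{s/2}e^{-2\pi\operatorname{tr}TY}.$$
Under the probability measure $\psi_T^2\,d^*Y$, the matrix $4\pi T^{1/2}YT^{1/2}$ has a Wishart law, with mean $s1_n$ and entries of variance $O(s)$.

Regard $\mu_F$ also as a $\Gamma$-invariant measure on $\mathbb H_n$. By (Q3) and $\Gamma_n(s)/\Gamma_n(k)\asymp k^{-N}$,
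$$d\mu_F=\gamma_F\,k^{-N}\Big|\sum_TA(T)\psi_T(Y)e(\operatorname{tr}TX)\Big|^2dX\,d^*Y,\qquad\gamma_F\asymp1.\tag{8.1}$$

### Proof of Theorem 1

*No mass escapes.* Let $\mathfrak F$ be Siegel's fundamental domain. Its subsets $\{\det Y\le R\}$ are compact. We have
$$\int(\det Y)^{n+1}\psi_T^2\,d^*Y\ll(k^n/D_T)^{n+1}.$$
Integrate (8.1) over $X$ modulo $1$ and over Minkowski-reduced $Y$ with $\det Y>R$, and unfold. By Markov's inequality and Lemma 4.2, for $R\ge1$,
$$\begin{aligned}\mu_F\{Z\in\mathfrak F:\det Y>R\}&\ll k^{-N}\sum_{T/\sim}\frac{A(T)^2}{|\mathrm{Aut}\,T|}\min\Big\{1,\Big(\frac{k^n}{RD_T}\Big)^{n+1}\Big\}\\&\ll R^{-(n+1)/2}+k^{9/10-n/2+\varepsilon}R^{-n/2}\ \ll\ R^{-n/2}.\end{aligned}\tag{8.2}$$
So the measures $\mu_F$ are tight. Also, $(\det Y)^a$ is uniformly integrable on $\mathfrak F$ for $a<n/2$. It remains to show that every weak limit $\mu_\infty$ equals $\mu$.

*The nonzero Fourier coefficients of $\mu_\infty$ vanish.* Let $W\in C_c^\infty(\mathcal P)$ and $0\ne S\in\Lambda$. By (8.1),
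$$\int_{X\bmod1}W(Y)e(\operatorname{tr}SX)\,d\mu_F=\gamma_Fk^{-N}\sum_TA(T)A(T+S)\int W\psi_T\psi_{T+S}\,d^*Y.\tag{8.3}$$

Let $\eta_1,\dots,\eta_n$ be the eigenvalues of $4\pi TY/s$. By Stirling's formula,
$$\psi_T(Y)^2\ll k^{O(1)}\exp\Big(-s\sum_j(\eta_j-1-\log\eta_j)\Big).$$
Choose a compact $K\subset\mathcal P$ so large that some $\eta_j$ lies outside $[\frac12,2]$ whenever $Y\in\operatorname{supp}W$ and $T\notin kK$. For such $Y$ and $T$ we have $\psi_T(Y)\ll k^{O(1)}e^{-c(k+\operatorname{tr}T)}$ with $c>0$. Since $A(T)\ll(kD_T)^{O(1)}$, these $T$ contribute $o(1)$ to (8.3).

For $T\in kK$,
$$\int\psi_T\psi_{T+S}\,d^*Y=\Big(\frac{\sqrt{\det T\,\det(T+S)}}{\det(T+S/2)}\Big)^s=1+O(1/k).$$
So $\|\psi_T-\psi_{T+S}\|\ll k^{-1/2}$. Together with the concentration of the Wishart law, this gives
$$\int W\psi_T\psi_{T+S}\,d^*Y=W\big((4\pi T/k)^{-1}\big)+o(1)$$
uniformly for $T\in kK$. By (4.1) and Corollary 7.4, the expression (8.3) tends to $0$.

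*Identification of the limit.* We have shown that $\mu_\infty$, as a Radon measure on $\mathbb H_n$, is invariant under every translation by a real symmetric matrix. It is also invariant under $Z\mapsto-Z^{-1}$. These maps generate the action of $\mathrm{Sp}_{2n}(\mathbb R)$, so $\mu_\infty$ is a multiple of the invariant measure. By (8.2) it has mass one on $\Gamma\backslash\mathbb H_n$. Hence $\mu_\infty=\mu$. ∎

### Proof of Corollary 2

We use the argument of Shiffman–Zelditch [SZ] and Rudnick [R], as in [JLS]. Normalize $\langle F,F\rangle=1$ and put $U_F=k^{-1}\log|F|^2$, which is plurisubharmonic. The sub-mean value inequality for $|F|^2$ on small balls gives
$$U_F\le-\log\det Y+o(1)$$
locally uniformly.

By Theorem 1, no subsequence of $U_F$ tends to $-\infty$ locally uniformly. So every subsequence has a further subsequence converging in $L^1_{\rm loc}$ to a plurisubharmonic function $U\le-\log\det Y$.

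Suppose this inequality is strict at some point. By upper semicontinuity and Hartogs' lemma, $|F|^2(\det Y)^k$ is then exponentially small on a fixed neighbourhood of that point. This contradicts Theorem 1.

Hence $U_F\to-\log\det Y$ in $L^1_{\rm loc}$. Apply $\frac i{2\pi}\partial\bar\partial$ and the Poincaré–Lelong formula. ∎
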